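# Exactness of the four-dimensional surgery sequence at the normal invariants for all torsion-free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact oriented topological 4-manifold whose fundamental group has no element of order two. We prove that every degree one normal map to $X$ with vanishing simple surgery obstruction is normally bordant to a simple homotopy equivalence. We do not assume that the group is good or that an assembly map is injective. There is no condition on the intersection form, on $w_2$, or on Kirby–Siebenmann invariants.

## 1. Introduction

Throughout, $X$ is a compact connected oriented topological 4-manifold, $\pi=\pi_1X$, and $c\colon X\to B\pi$ is the classifying map. Normal maps and homotopy equivalences have degree one and are homeomorphisms on the boundary. Bordisms are relative to the boundary. We study the exactness of

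$$\mathcal S^s(X)\longrightarrow \mathcal N(X)\xrightarrow{\ \sigma\ }L_4^s(\mathbb Z\pi).\tag{1}$$

Exactness means that every normal map $f\colon M\to X$ with $\sigma(f)=0$ is normally bordant to a simple homotopy equivalence. We write $\kappa_2\colon H_2(\pi;\mathbb F_2)\to L_4^s(\mathbb Z\pi)$ for the degree two component of the assembly map.

### Previous results

* Freedman and Quinn [FQ] proved exactness when $\pi$ is good. Groups of subexponential growth are good [KQ], and Krushkal [Kr] recently found further good groups. A recent preprint [OA] announces that no group containing a nonabelian free group is good. We do not use that result.
* Krushkal and Lee [KL] proved exactness for closed targets with free fundamental group and intersection form extended from $\mathbb Z$.
* Hegenbarth and Repovš [HR, Theorem 1.2] proved it for closed spin targets with the fundamental group of an oriented aspherical surface and intersection form extended from $\mathbb Z$. They also treated certain manifolds with torus knot groups. Yamasaki [Ya] extended those examples to other 3-manifold groups.
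* The most general result I know for groups not assumed good is Khan's [Kh, Theorem 4.1], which extends work of Wall and of Cochran–Habegger [CH]. It has two restrictions. It assumes that $\kappa_2$, taken with values in $L^h_4$, is injective on $c_*(\ker w_2)$. It also covers only normal maps with $\operatorname{ks}(M)=\operatorname{ks}(X)$.

For torsion-free groups, injectivity of $\kappa_2$ is predicted by the integral Novikov conjecture [Da]. It is known, for example, for torsion-free groups satisfying the Farrell–Jones conjecture.

### New results

We remove both of Khan's restrictions. Define two subgroups of $H_2(\pi;\mathbb F_2)$.

* $P(\pi)$ is generated by the images of $H_2(C;\mathbb F_2)$ for the subgroups $C\le\pi$ of order two.
* $T(\pi)$ is generated by the images of the fundamental classes of the torus and the Klein bottle under those homomorphisms $\langle a,b\mid bab^{-1}=a^{\pm1}\rangle\to\pi$ that send $a$ to an element of 2-power order.

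If $a\mapsto 1$, the homomorphism factors through $\mathbb Z$ and contributes nothing. So $T(\pi)=0$ when $\pi$ has no element of order two.

**Theorem A.** *The sequence (1) is exact if $\pi$ has no element of order two. More generally, it is exact if $T(\pi)\subseteq P(\pi)$. This holds whenever every element of order two has cyclic centraliser.*

The last condition includes, for example, Fuchsian groups and free products of cyclic groups. Theorem A follows from two independent results, each valid for every fundamental group.

**Theorem B.** *If $x\in H_2(X;\mathbb F_2)$ and $c_*x\in P(\pi)$, then $x$ is the Kervaire class of a simple homotopy equivalence $X'\to X$.*

**Theorem C.** *For every group $\pi$ we have $\ker\kappa_2\subseteq T(\pi)$. In particular, $\kappa_2\colon H_2(\pi;\mathbb F_2)\to L_4^s(\mathbb Z\pi)$ is injective if $\pi$ has no element of order two.*

**Corollary D.**

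1. *Theorem A also holds for a finite oriented Poincaré 4-complex that is simple homotopy equivalent to a closed manifold.*
2. *Let $\pi$ be arbitrary. If the universal cover of $X$ is not spin, there is a simple homotopy equivalence $X'\to X$ with $\operatorname{ks}(X')\ne\operatorname{ks}(X)$.*
3. *If $X$ is smooth and $\pi$ has no element of order two, the smooth version of (1) is exact.*
4. *Simple homotopy equivalent closed oriented smooth 4-manifolds are stably diffeomorphic if their fundamental group has no element of order two.*

The Poincaré complexes in [KL] and [HR, Theorem 1.2] are shown there to be homotopy equivalent to manifolds, and their Whitehead groups vanish. So part 1 contains those theorems. Part 2 was known for good groups, by the star construction of [FQ, §§10.3–10.4]. Parts 3 and 4 were known under injectivity hypotheses on $\kappa_2$ [Kh, Da, KNV].

We do not decide which Poincaré complexes are homotopy equivalent to manifolds, and we do not prove exactness for all groups with 2-torsion. The proof of Theorem C needs the simple decoration, which is also the one used in [HR].

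### Sources of the ideas

The proof of Theorem B adapts the method used to slice Whitehead doubles of boundary links [Fr, FT]; compare [CFT].

For finite 2-groups, $\kappa_2$ was studied by 2-adic methods by Hambleton–Milgram–Taylor–Williams, Milgram–Oliver and Hambleton–Ünlü; see [HMTW, HU]. Section 4 gives a substitute, valid for all groups, for the Oliver–Taylor logarithm [Ol] used there. Its construction was suggested by the cyclotomic trace [BHM]. Deninger [De] proved an analogue of Proposition 4.1 for residually finite groups.

## 2. Quoted results and first deductions

We use the following standard facts.

**(F1)** There is a bijection $\mathcal N(X)\to\mathbb Z\oplus H_2(X;\mathbb F_2)$ sending $f\colon M\to X$ to $(\operatorname{sig}f,\operatorname{kerv}f)$. Here $\operatorname{sig}f=(\operatorname{sign}M-\operatorname{sign}X)/8$. The *Kervaire class* $\operatorname{kerv}f$ is characterised as follows: its intersection number with a properly embedded surface $S$ is the Arf invariant of the transverse preimage $f^{-1}(S)\to S$. Moreover,
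$$\operatorname{ks}(M)-\operatorname{ks}(X)\equiv\operatorname{sig}f+\operatorname{kerv}f\cdot\operatorname{kerv}f\pmod 2 .$$
See [KT] and [Kh, §1].

**(F2)** The homomorphism $\kappa_2$ is natural in the group, and
$$\sigma(f)=(\operatorname{sig}f)[E_8]+\kappa_2(c_*\operatorname{kerv}f).$$
See [Da, Proposition 3.6] and [KNV, §2]. The bounded case follows from the closed case by gluing on a copy of $-X$ and using the fold map.

**(F3)** For homotopy equivalences, $\operatorname{kerv}(f\circ g)=\operatorname{kerv}f+f_*\operatorname{kerv}g$ [Ra].

**(F4)** The group $L_4^s(\mathbb Z[\mathbb Z^2])\cong\mathbb Z\oplus\mathbb Z/2$ is generated by $[E_8]$ and $\kappa_2[T^2]$. This follows from Shaneson's splitting theorem [Sh].

**(F5)** Every integral homology 3-sphere bounds a compact contractible topological 4-manifold. Every connected 4-manifold is smoothable away from an interior point [FQ, §§9.3 and 8.2].

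**(F6)** (Embedding up to $s$-cobordism, [FQ, Theorem 6.1].) Let $a',b'$ be framed immersed spheres in a compact 4-manifold $W$, with a distinguished intersection point. Suppose that all other intersections and self-intersections are paired by Whitney discs, and that $\pi_1(a'\cup b')\to\pi_1W$ is trivial. Then there is an $s$-cobordism from $W$ to a manifold $W'$ such that $a'\vee b'$ is homotopic, in the cobordism, to an embedded framed transverse pair of spheres in $W'$. There is no hypothesis on $\pi_1W$.

**Proof of Theorem A from Theorems B and C.** Let $\sigma(f)=0$. Mapping $\pi$ to the trivial group in (F2) gives $\operatorname{sig}f=0$. Hence
$$c_*\operatorname{kerv}f\in\ker\kappa_2\subseteq T(\pi)\subseteq P(\pi).$$
Theorem B gives a simple homotopy equivalence with the same Kervaire class as $f$. By (F1) it is normally bordant to $f$.

Now suppose that every involution has cyclic centraliser. Consider a homomorphism as in the definition of $T(\pi)$, with $a$ mapping nontrivially. Its image centralises the unique involution $t$ that is a power of the image of $a$. So it factors through a finite cyclic group $C$ containing $t$. The map $H_2(\langle t\rangle;\mathbb F_2)\to H_2(C;\mathbb F_2)$ is onto, so $T(\pi)\subseteq P(\pi)$. ∎

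**Proof of Corollary D.** For part 1, compose normal maps with the given simple homotopy equivalence.

For part 2, apply Theorem B to a spherical class of odd self-intersection and use the formula in (F1).

For part 3, let $f$ be a smooth normal map with $\sigma(f)=0$. Then $\operatorname{sig}f=0$. The class $\operatorname{kerv}f$ is spherical by Theorem C and has even self-intersection by (F1). It is therefore the Kervaire class of a Novikov pinch map, which is a simple self-equivalence of $X$ [CH; KT, Theorem 18; Kh, §3]. For orientable $X$, smooth normal invariants inject into topological ones [Kh, Proposition 2.1]. So $f$ is smoothly normally bordant to the pinch map.

For part 4, by [KNV, Theorem A and the remark after it], simple homotopy equivalence implies stable diffeomorphism when $\ker\kappa_2=0$. ∎

## 3. Proof of Theorem B

We first construct a homotopy equivalence onto a disc bundle over $\mathbb{RP}^2$. We insert it into $X\#(S^2\times S^2)$ and then remove the extra summand using (F6).

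### 3.1 The model

Let $\nu$ be a linear $D^2$-bundle over $\mathbb{RP}^2$ with orientable total space. Write $\mathbb{RP}^2=\mathrm{Mb}\cup D$, the union of a Möbius band and a disc. Trivialise $\nu|_D=D\times D^2$ and put $V=\partial D\times D^2$.

The restriction $B$ of $\nu$ to the core of $\mathrm{Mb}$ is the mapping torus of a reflection of $D^2$. The restriction $\nu|_{\mathrm{Mb}}$ is the mapping cylinder of a double cover $V\to B$.

Let $F$ be a torus with an open disc removed. Choose an orientation-reversing diffeomorphism $\mu$ of $F$ that is a reflection on a collar of $\partial F$ and acts on $H_1(F)$ by
$$\begin{pmatrix}1&1\\1&0\end{pmatrix}.$$
Let $B'$ be its mapping torus, the compact Gieseking manifold. Collapsing the complement of the collar gives a map $F\to D^2$. This induces a fibre-preserving map $B'\to B$ that is a homeomorphism on the boundary.

Pulling back $V\to B$ gives a double cover $Y\to B'$ and a map $Y\to V$. The manifold $Y$ fibres over $\partial D$ with fibre $F$ and monodromy $\mu^2$. On $H_1(F)$, the map $\mu^2-1=\mu$ is invertible. By the Wang sequence, $Y\to V$ is a homology equivalence. Therefore
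$$\Sigma=Y\cup(D\times\partial D^2)\longrightarrow V\cup(D\times\partial D^2)=\partial(D\times D^2)$$
is a homology equivalence, and $\Sigma$ is a homology sphere.

Let $C$ be a compact contractible manifold with boundary $\Sigma$, and extend this map to $C\to D\times D^2$. Let $Q$ be the mapping cylinder of $Y\to B'$, which is an interval bundle over $B'$. We obtain a map of 4-manifolds
$$g\colon\nu'=Q\cup_YC\longrightarrow\nu$$
that is a homeomorphism on the boundary.

**Lemma 3.1.** *The map $g$ is a simple homotopy equivalence, and $\operatorname{kerv}g=[\mathbb{RP}^2]$.*

*Proof.* By van Kampen's theorem, $\pi_1\nu'=\pi_1B'/\pi_1Y=\mathbb Z/2$, and $g$ is an isomorphism on $\pi_1$. On universal covers, $g$ is the map
$$C\cup(Y\times I)\cup C\longrightarrow D^4\cup(V\times I)\cup D^4 .$$
This is a homology equivalence by Mayer–Vietoris. So $g$ is a homotopy equivalence. It is simple because $\operatorname{Wh}(\mathbb Z/2)=0$.

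Over the interior of $\mathrm{Mb}$, the map $g$ is a family of normal maps $F\to D^2$. The Kervaire quadratic form on $H_1(F;\mathbb F_2)$ is locally constant in this family, so it is invariant under $\mu^2$. Now $\mu^2$ permutes the three nonzero vectors cyclically. A quadratic refinement of the intersection form that is constant on these vectors takes the value 1 on each, so it has Arf invariant 1. Thus $\operatorname{kerv}g$ has intersection number 1 with a fibre of $\nu$. ∎

**Lemma 3.2.** *For distinct points $p_1,\dots,p_m\in\operatorname{int}D$, the circles $L_i=\{p_i\}\times\partial D^2\subset\Sigma$ bound pairwise disjoint generically immersed discs $\Delta_i$ in $C$. Each $\Delta_i$ can be chosen with signed count of double points equal to zero.*

*Proof.* Join the points $p_i$ to $\partial D$ by disjoint arcs $\alpha_i$. Take the union of $\alpha_i\times\partial D^2$ with the fibre of $Y$ over the endpoint of $\alpha_i$. This gives pairwise disjoint Seifert surfaces $F_i$ for the $L_i$.

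We now use the Milnor group argument of [FT], working in a smoothing of $C$ minus a point. Suppose that $\Delta_1,\dots,\Delta_k$ have been constructed.

The surfaces $F_1,\dots,F_k$ define a homomorphism from $\pi_1(\Sigma\setminus(L_1\cup\dots\cup L_k))$ to a free group of rank $k$. It is an isomorphism on $H_1$ and is onto on $H_2$. By Stallings' theorem [St], it is an isomorphism on all lower central quotients. It kills $L_{k+1}$, because $L_{k+1}$ misses $F_1,\dots,F_k$. So $L_{k+1}$ lies in every term of the lower central series.

The group $\Gamma=\pi_1(C\setminus(\Delta_1\cup\dots\cup\Delta_k))$ is normally generated by meridians $m_1,\dots,m_k$. Its quotient by all the relators $[m_i,hm_ih^{-1}]$, with $h\in\Gamma$, is generated by $k$ abelian normal subgroups. This quotient is nilpotent by Fitting's theorem, so $L_{k+1}$ is trivial in it. Only finitely many relators are needed to kill $L_{k+1}$.

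Each such relator can be imposed on $\Gamma$ by a finger move of $\Delta_i$ through itself. After these moves the discs are still pairwise disjoint, and $L_{k+1}$ is null-homotopic in their complement. A generic null-homotopy gives $\Delta_{k+1}$.

Finally, add local kinks to make each signed count zero. ∎

### 3.2 Inserting the model

**Proposition 3.3.** *For every map $r\colon\mathbb{RP}^2\to X$ there is a simple homotopy equivalence $f\colon X'\to X$ with $\operatorname{kerv}f=r_*[\mathbb{RP}^2]$.*

*Proof.* **Step 1: embed after one stabilisation.** By (F5), we may take $r$ to be a smooth generic immersion into a smooth open subset of $\operatorname{int}X$. Form $X_1=X\#(S^2\times S^2)$ in that subset, away from the image of $r$. Let $a\vee b\subset X_1$ be the standard transverse pair of spheres, and let $\rho\colon X_1\to X_1/(a\vee b)\cong X$ be the collapse.

Tube $r$ into a parallel copy of $b$. The result meets each nearby parallel copy of $a$ exactly once. Remove each double point by Norman's trick: tube one sheet, along an arc in the other sheet, into a separate parallel copy of $a$. This gives an embedded projective plane $\Pi\subset X_1$ with $\rho_*[\Pi]=r_*[\mathbb{RP}^2]$.

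Make $\Pi$ transverse to $a$ and $b$ and disjoint from $a\cap b$. Choose a tubular neighbourhood $\nu$ of $\Pi$ that meets $a\cup b$ in the fibres over points $p_1,\dots,p_m$. Choose the disc $D\subset\Pi$ to contain all these points in its interior.

**Step 2: replace $\nu$.** Put $X_1'=(X_1\setminus\operatorname{int}\nu)\cup\nu'$. Extend $g$ by the identity to $g_1\colon X_1'\to X_1$. By Lemma 3.1 and the sum formula for Whitehead torsion, $g_1$ is a simple homotopy equivalence with $\operatorname{kerv}g_1=[\Pi]$.

In $a$ and $b$, replace the fibre over each $p_i$ by the disc $\Delta_i$ of Lemma 3.2. We obtain immersed spheres $a',b'$ in $X_1'$ that meet each other in exactly one point. Since $g(C)$ lies in the ball $D\times D^2$, the map $g_1\circ(a'\vee b')$ is homotopic to $a\vee b$. In particular, $a'$ and $b'$ have homological self-intersection zero. Their signed counts of double points are zero, so they are framed.

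The group $\pi_1(a'\cup b')$ is generated by conjugates of loops in the discs $\Delta_i\subset C$. It therefore maps trivially to $\pi_1X_1'$. The double points of each $\Delta_i$ are paired by Whitney discs, since $C$ is simply connected.

**Step 3: destabilise.** Apply (F6). A framed embedded transverse pair has a neighbourhood homeomorphic to $S^2\times S^2$ minus an open ball. So $X_1'$ is $s$-cobordant to a manifold $X'\#(S^2\times S^2)$ whose standard pair $a''\vee b''$ is homotopic to $a'\vee b'$ in the cobordism.

Compose the resulting equivalence with $g_1$. This gives a simple homotopy equivalence
$$h\colon X'\#(S^2\times S^2)\to X_1,\qquad \operatorname{kerv}h=[\Pi].$$
After a homotopy, $h$ maps $a''\vee b''$ homeomorphically onto $a\vee b$. Collapsing both wedges gives a map $f\colon X'\to X$ with $f\rho'=\rho h$, where $\rho'$ collapses $a''\vee b''$. By the gluing theorem and the sum formula, $f$ is a simple homotopy equivalence.

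It remains to compute $\operatorname{kerv}f$. Since $S^2\times S^2$ is stably parallelisable, $\rho'$ is covered by a map of stable normal bundles. So bundle data for $f$ induce bundle data for $h$. The normal invariant of a homotopy equivalence does not depend on the choice of bundle data.

Every class in $H_2(X,\partial X;\mathbb F_2)$ is represented by a surface $S$ missing the point $\rho(a\vee b)$. Over $S$, the normal maps $f$ and $h$ now coincide. Hence $\operatorname{kerv}f=\rho_*\operatorname{kerv}h=r_*[\mathbb{RP}^2]$. ∎

**Proof of Theorem B.** Each generator of $P(\pi)$ is represented by a map $\mathbb{RP}^2\to X$. The kernel of $c_*$ on $H_2(X;\mathbb F_2)$ consists of spherical classes. These are also represented by maps of $\mathbb{RP}^2$, using the collapse $\mathbb{RP}^2\to S^2$. So $x$ is a finite sum of classes $r_{i*}[\mathbb{RP}^2]$.

Realise the first summand by Proposition 3.3. Transfer the remaining maps $r_i$ to the new manifold by a homotopy inverse, and repeat. By (F3), the composite equivalence has Kervaire class $x$. ∎

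## 4. A 2-adic logarithm for arbitrary groups

Let $G$ be any group with a central element $z$ of order two, and put $\pi=G/\langle z\rangle$. Let $\chi\colon G\to\mathbb Z$ be a class function with $\chi(zg)=-\chi(g)$.

Write $\mathbb Z_2$ for the 2-adic integers, $R$ for the 2-adic completion of $\mathbb ZG$, and $I=(1-z)R$. Then $I^k=2^{k-1}I$. The map $\tau=\chi\circ\operatorname{tr}\colon M_n(R)\to\mathbb Z_2$ is a continuous trace. For $A=1+(1-z)Z$ in the group $1+M_n(I)$, define
$$\ell(A)=\tau(\log A)=\sum_{k\ge1}(-1)^{k-1}\frac{2^k}{k}\,\tau(Z^k)\in\mathbb Z_2.\tag{2}$$

The function $\ell$ is invariant under conjugation by $GL_n(R)$. It is also a homomorphism. Indeed, by the Campbell–Hausdorff formula, each homogeneous part of
$$\log((1+x)(1+y))-\log(1+x)-\log(1+y)$$
is a rational combination of commutators, and these three series converge for $x,y\in M_n(I)$.

**Proposition 4.1.** *If $A$ lies in the commutator subgroup of $GL_n(\mathbb ZG)$ and $A\equiv1$ modulo $1-z$, then $\ell(A)=0$.*

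*Proof.* Fix $q=2^m$ with $m\geq1$. We construct a homomorphism $GL_n(\mathbb ZG)\to\mathbb Z/q$ that equals $2\ell$ modulo $q$ on matrices congruent to $1$ modulo $1-z$. Such a homomorphism kills commutators. Since $m$ is arbitrary, the proposition follows.

Let $S_-=M_n(\mathbb ZG/(1+z))$ and $S_+=M_n(\mathbb Z\pi)$. For $A\in M_n(\mathbb ZG)$, write $A_\pm$ for its images in these rings. The trace $\tau$ factors through $S_-$.

The ring $S_+$ has a $\mathbb Z$-basis consisting of the matrices $b=ge_{ij}$ with $g\in\pi$. Lifting each $g$ to $G$ gives a basis $\{\tilde b\}$ of $S_-$, in which each $\tilde b$ is determined up to sign. The coefficient of $\tilde b$ in $A_-$ is congruent modulo 2 to the coefficient of $b$ in $A_+$.

Put $\mathcal A=S_-^{\otimes q}$, with tensor products over $\mathbb Z$. Define
$$\zeta(a_1\otimes\dots\otimes a_q)=a_2\otimes\dots\otimes a_q\otimes a_1,\qquad N=\sum_{i=0}^{q-1}\zeta^i,$$
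$$t(a_1\otimes\dots\otimes a_q)=\tau(a_1\cdots a_q).$$
Since $\tau$ is a trace,
$$t(\zeta a)=t(a),\qquad t(ab)=t(b\,\zeta(a))\qquad(a,b\in\mathcal A).\tag{3}$$
The image $N\mathcal A$ is a two-sided ideal of the fixed ring $\mathcal A^\zeta$. Let $K$ be the group of units of $\mathcal A^\zeta$ that are congruent to 1 modulo $N\mathcal A$.

**Step 1: two congruent representations.** Define an additive map $\Delta\colon S_+^{\otimes q/2}\to\mathcal A$ on basis elements by
$$\Delta(b_1\otimes\dots\otimes b_{q/2})=(\tilde b_1\otimes\dots\otimes\tilde b_{q/2})^{\otimes2}.$$
Each sign occurs twice, so $\Delta$ is multiplicative. In particular $e=\Delta(1)$ is idempotent. Thus
$$\Theta(A)=A_-^{\otimes q},\qquad \Theta'(A)=\Delta(A_+^{\otimes q/2})+1-e$$
define homomorphisms $GL_n(\mathbb ZG)\to(\mathcal A^\zeta)^\times$.

We claim that they agree modulo $N\mathcal A$. The shift $\zeta$ permutes the basis words of $\mathcal A$. So an invariant element lies in $N\mathcal A$ exactly when the coefficient of each word is divisible by the order of the stabiliser of that word.

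A word with stabiliser of order $d\ge2$ has the form $v^{\otimes d}$. Its coefficient in $A_-^{\otimes q}-\Delta(A_+^{\otimes q/2})$ is $\alpha^d-\beta^{d/2}$, for integers $\alpha\equiv\beta\pmod2$. This is divisible by $d$, because $\alpha^2\equiv\beta\pmod 2$ and $d$ is a power of two. So this difference lies in $N\mathcal A$. Taking $A=1$ shows that $1-e\in N\mathcal A$. Therefore
$$\Theta(A)\Theta'(A)^{-1}\in K.\tag{4}$$

**Step 2: a homomorphism $\gamma\colon K\to\mathbb Z/q$.** Let $\Lambda=\bigoplus_{i\in\mathbb Z/q}(\mathcal A/q)\,s^i$ be the crossed product, with $s^q=1$ and $sas^{-1}=\zeta(a)$. Define
$$\partial\Big(\sum a_is^i\Big)=\sum i\,a_is^i,\qquad \theta\Big(\sum a_is^i\Big)=t(a_1)\in\mathbb Z/q .$$
Then $\partial$ is a derivation and $\theta\partial=\theta$. By (3), $t(a\,\zeta^i(b))=t(b\,\zeta^{1-i}(a))$ for all $i$, so $\theta$ is a trace. It follows that
$$\delta(y)=\theta(y^{-1}\partial y)$$
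is a homomorphism $\Lambda^\times\to\mathbb Z/q$.

Put $\varepsilon=\sum_is^i$. It commutes with $\mathcal A^\zeta$, and $\varepsilon w\varepsilon=N(w)\varepsilon$ for $w\in\mathcal A$. If $B=1+N(w)\in K$, then $1+w\varepsilon$ is a unit of $\Lambda$, with inverse $1-wB^{-1}\varepsilon$. Set
$$\gamma(B)=2\,\delta(1+w\varepsilon).$$

To see that this is well defined, suppose $N(w')=N(w)$. Then
$$(1+w'\varepsilon)(1+w\varepsilon)^{-1}=1+y,\qquad y=w''\varepsilon,\qquad w''=(w'-w)B^{-1}.$$
Here $N(w'')=0$, so $y^2=0$ and $\delta(1+y)=\theta(y)-\theta(y\,\partial y)$. The first term vanishes because $q\,t(w'')=t(Nw'')=0$ in $\mathbb Z$. For the second, $2\theta(y\,\partial y)=\theta(\partial(y^2))=0$. So $2\delta(1+y)=0$, as required.

The map $\gamma$ is a homomorphism. Indeed, if $w_3=w_1+w_2+w_1N(w_2)$, then
$$(1+w_1\varepsilon)(1+w_2\varepsilon)=1+w_3\varepsilon,\qquad (1+Nw_1)(1+Nw_2)=1+Nw_3 .$$
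It is invariant under conjugation by $(\mathcal A^\zeta)^\times$, because such a conjugation commutes with $N$ and fixes $\varepsilon$. Together with (4), this shows that
$$A\longmapsto\gamma\big(\Theta(A)\Theta'(A)^{-1}\big)\tag{5}$$
is a homomorphism $GL_n(\mathbb ZG)\to\mathbb Z/q$.

**Step 3: evaluation.** Let $A=1+(1-z)Z\in GL_n(\mathbb ZG)$. Then $\Theta'(A)=1$ and
$$\Theta(A)=(1+2Z_-)^{\otimes q}=1+\sum_{\emptyset\ne J\subseteq\mathbb Z/q}2^{|J|}Z_J ,$$
where $Z_J$ has $Z_-$ in the positions of $J$ and 1 elsewhere.

If $J$ has stabiliser of order $d$, its orbit contributes $(2^{|J|}/d)N(Z_J)$. Since $d$ is a power of two and $d\le|J|$, the number $2^{|J|}/d$ is an even integer. So $\Theta(A)=1+2N(w)$ for some $w\in\mathcal A$.

Put $y=w\varepsilon$. Then $y^k=wN(w)^{k-1}\varepsilon$, and modulo $q$ we have
$$k\,\theta(y^{k-1}\partial y)=\theta(\partial(y^k))=\theta(y^k)=t\big(wN(w)^{k-1}\big)=\tfrac1q\,t\big(N(w)^k\big).$$
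Since $2^k/k\in\mathbb Z_2$, it follows that, modulo $q$,
$$\delta(1+2y)=\sum_{k\ge1}(-1)^{k-1}2^k\,\theta(y^{k-1}\partial y)=\frac1q\sum_{k\ge1}(-1)^{k-1}\frac{2^k}{k}\,t\big(N(w)^k\big)=\frac1q\,t\big(\log\Theta(A)\big).$$
The last logarithm is taken in the 2-adic completion of $\mathcal A$.

Finally, $\Theta(A)$ is the product of the $q$ commuting elements $1\otimes\dots\otimes A_-\otimes\dots\otimes1$. Hence $t(\log\Theta(A))=q\,\tau(\log A_-)=q\,\ell(A)$. So (5) takes the value $2\ell(A)$ modulo $q$. ∎

## 5. Proof of Theorem C

Keep the notation of Section 4. Let $u\in H^2(\pi;\mathbb F_2)$ classify the central extension $G\to\pi$. Call a class function $\chi\colon G\to\mathbb Z$ *admissible* if, for all $g$,
$$\chi(1)=1,\qquad \chi(zg)=-\chi(g),\qquad\chi(g^{-1})=\chi(g),\qquad\chi(g^2)\equiv\chi(g)\pmod2 .$$
We use such a function to construct a homomorphism $L_4^s(\mathbb Z\pi)\to\mathbb Z/2$ whose composite with $\kappa_2$ is evaluation of $u$.

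**Lemma 5.1.** *If $u$ vanishes on $T(\pi)$, then an admissible function exists.*

*Proof.* Let $\Omega\subseteq G$ be the set of elements of 2-power order, including 1. Call two elements of $\Omega$ equivalent if one is conjugate to the other or to its inverse. We claim that multiplication by $z$ acts freely on the equivalence classes.

Otherwise $hgh^{-1}=zg^{\pm1}$ for some $g\in\Omega$ and $h\in G$. The images of $g$ and $h$ define a homomorphism from the torus group or the Klein bottle group to $\pi$. It does not lift to $G$, because multiplying $g$ or $h$ by $z$ does not change the value of the relator. So $u$ is nonzero on the corresponding generator of $T(\pi)$, a contradiction.

We can therefore choose $\chi=\pm1$ on $\Omega$, constant on equivalence classes, with $\chi(1)=1$ and $\chi(zg)=-\chi(g)$. Put $\chi=0$ outside $\Omega$. The congruence holds because $g\in\Omega$ if and only if $g^2\in\Omega$. ∎

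### 5.1 An invariant of simple quadratic forms

Fix an admissible $\chi$. Write $A^*$ for the conjugate transpose with respect to $g\mapsto g^{-1}$. Let $U(G)\subset GL(\mathbb ZG)$ be generated by the elementary matrices and the units $\pm g$. This is the kernel of the map to $\operatorname{Wh}(G)$. Put
$$\mathcal G=U(G)\cdot(1+M_\infty(I))\subset GL(R).$$
The map $U(G)\to U(\pi)$ is onto. So every lift to $\mathbb ZG$ of a matrix in $U(\pi)$ belongs to $\mathcal G$.

**Lemma 5.2.** *The function $\ell$ extends to a homomorphism $\ell\colon\mathcal G\to4\mathbb Z_2$ that vanishes on $U(G)$ and satisfies $\ell(A^*)=\ell(A)$.*

*Proof.* Let $A\in U(G)\cap(1+M_\infty(I))$. Its class in $K_1(\mathbb ZG)$ is that of some unit $\pm g$. Taking determinants over $\mathbb Z[\pi^{\mathrm{ab}}]$ shows that the sign is positive and that $g\in[G,G]\langle z\rangle$. So $A^2$ lies in the commutator subgroup of $GL(\mathbb ZG)$. Proposition 4.1 gives $2\ell(A)=0$, hence $\ell(A)=0$. Since $\ell$ is conjugation invariant, it extends to a homomorphism on $\mathcal G$ vanishing on $U(G)$.

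The identity $\ell(A^*)=\ell(A)$ follows from $\chi(g^{-1})=\chi(g)$.

By (2),
$$\ell(1+(1-z)Z)\equiv2\big(\tau(Z)-\tau(Z^2)\big)\pmod 4.$$
Modulo 2, the function $Z\mapsto\tau(Z^2)$ is additive. It agrees with $\tau$ modulo 2 on each matrix $ge_{ij}$, by admissibility. So $\ell$ takes values in $4\mathbb Z_2$. ∎

Recall from [Wa, Chapter 5] that elements of $L_4^s(\mathbb Z\pi)$ are represented by square matrices $\psi$ over $\mathbb Z\pi$ with $\psi+\psi^*\in U(\pi)$. Addition is block sum, and the hyperbolic form is zero. The matrix $\psi$ is identified with $S^*\psi S+\eta-\eta^*$ for $S\in U(\pi)$ and any $\eta$.

Choose a lift $\tilde\psi$ of $\psi$ to $\mathbb ZG$ and define
$$\Phi_\chi(\psi)=\tfrac14\,\ell(\tilde\psi+\tilde\psi^*)\bmod2 .$$

**Lemma 5.3.** *This defines a homomorphism $\Phi_\chi\colon L_4^s(\mathbb Z\pi)\to\mathbb Z/2$ that vanishes on the image of $L_4^s(\mathbb ZG)$.*

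*Proof.* Put $\lambda=\tilde\psi+\tilde\psi^*$. A different lift gives $\lambda'=\lambda+Y+Y^*$ with $Y\in M_n(I)$. For $S_1=1+\lambda^{-1}Y$ we compute
$$S_1^*\lambda S_1=\lambda'+Y_1+Y_1^*,\qquad Y_1=Y^*\lambda^{-1}\tilde\psi\lambda^{-1}Y\in M_n(I^2).$$
Repeat this over $R$, with $S_1^*\tilde\psi S_1$ and $-Y_1$ in place of $\tilde\psi$ and $Y$. The successive errors lie in $M_n(I^{2^j})$ and tend to zero. In the limit, $\lambda'=S^*\lambda S$ for some $S\in1+M_n(I)$. By Lemma 5.2,
$$\ell(\lambda')=\ell(\lambda)+2\ell(S)\equiv\ell(\lambda)\pmod 8 .$$
So $\Phi_\chi(\psi)$ does not depend on the lift.

The same congruence, applied to a lift of $S\in U(\pi)$, gives invariance under simple changes of basis. Adding $\eta-\eta^*$ to $\psi$ does not change $\lambda$ if we lift it to $\tilde\eta-\tilde\eta^*$. The function $\ell$ is additive under block sum.

Finally, if $\psi$ lifts to a simple form over $\mathbb ZG$, we may take $\lambda\in U(G)$, and then $\ell(\lambda)=0$. This applies in particular to the hyperbolic form. ∎

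The construction is natural. Let $j\colon G'\to G$ be a homomorphism carrying the distinguished central involution of $G'$ to $z$. Then $\chi\circ j$ is admissible, and the definitions give
$$\Phi_\chi\circ j_*=\Phi_{\chi\circ j}.\tag{6}$$

### 5.2 The torus

Let
$$G_0=\langle x,y,z\mid z\text{ central},\ z^2=1,\ x^{-1}yxy^{-1}=z\rangle.$$
This is the central extension of $\mathbb Z^2$ with nonzero class $u_0$. Let $\chi_0$ be the admissible function supported on $\{1,z\}$.

**Lemma 5.4.** $\Phi_{\chi_0}(\kappa_2[T^2])=1$.

*Proof.* The form $E_8$ lifts to $\mathbb ZG_0$, so $\Phi_{\chi_0}(E_8)=0$. By (F4), it suffices to find one form on which $\Phi_{\chi_0}$ is nonzero. We use a version of the classical product of the Arf form with the torus.

In $\mathbb ZG_0$ put $a=1-x$ and $b=1-y$, and set
$$\alpha=\begin{pmatrix}a&ab-1\\1&b\end{pmatrix}=\begin{pmatrix}a&-1\\1&0\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix}\in U(G_0),\qquad v=\begin{pmatrix}a\\ \bar b\end{pmatrix}.$$
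Using $a\bar a=a+\bar a$ and $\bar bb=b+\bar b$, direct multiplication gives
$$\alpha+\alpha^*=vv^*,\qquad \alpha^{-1}=\begin{pmatrix}b&1-ba\\-1&a\end{pmatrix},$$
$$v^*\alpha^{-1}v=\bar a\bar b-x^{-1}bay^{-1}=1-x^{-1}yxy^{-1}=1-z .$$

Define integer matrices
$$W=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad J=W-W^T,\qquad Z=J^{-1}W^T=\begin{pmatrix}-1&-1\\1&0\end{pmatrix},$$
and let $\tilde\psi=W\otimes\alpha$. Then
$$\lambda=\tilde\psi+\tilde\psi^*=J\otimes\alpha+W^T\otimes vv^*=(J\otimes\alpha)(1+BC),$$
where $B=Z\otimes\alpha^{-1}v$ and $C=1_2\otimes v^*$.

The matrix $J\otimes\alpha$ lies in $U(G_0)$. The matrices $1+BC$ and $1+CB=1+(1-z)Z$ are the two Schur complements of $\left(\begin{smallmatrix}1&B\\-C&1\end{smallmatrix}\right)$. So they differ stably by left and right multiplication by elements of $U(G_0)$.

Setting $z=1$ shows that $\tilde\psi$ projects to a simple form $\psi$ over $\mathbb Z[\mathbb Z^2]$. Moreover,
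$$\ell(\lambda)=\ell(1+(1-z)Z)=\log\det(1+2Z)=\log3=\tfrac12\log(1+8)\equiv4\pmod8 .$$
Thus $\Phi_{\chi_0}(\psi)=1$. ∎

### 5.3 The general case

**Proposition 5.5.** *If $\chi$ is admissible, then $\Phi_\chi(\kappa_2\xi)=\langle u,\xi\rangle$ for every $\xi\in H_2(\pi;\mathbb F_2)$.*

*Proof.* Let $G_1=(G\times G_0)/\langle(z,z)\rangle$. It is a central extension of $\pi\times\mathbb Z^2$. Its class $u_1$ is the sum of the pullbacks of $u$ and $u_0$. The function $\chi_1(g,g_0)=\chi(g)\chi_0(g_0)$ is well defined and admissible on $G_1$. It restricts to $\chi$ on $G$ and to $\chi_0$ on $G_0$.

Using the inclusions of the two factors, put
$$\xi_1=\xi+\langle u,\xi\rangle[T^2]\in H_2(\pi\times\mathbb Z^2;\mathbb F_2).$$
Then $\langle u_1,\xi_1\rangle=0$. The five-term exact sequence of the extension contains
$$H_2(G_1;\mathbb F_2)\longrightarrow H_2(\pi\times\mathbb Z^2;\mathbb F_2)\xrightarrow{\ \langle u_1,-\rangle\ }\mathbb F_2 ,$$
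so $\xi_1$ lifts to $H_2(G_1;\mathbb F_2)$. By naturality, $\kappa_2\xi_1$ comes from $L_4^s(\mathbb ZG_1)$. Lemma 5.3, formula (6) and Lemma 5.4 now give
$$0=\Phi_{\chi_1}(\kappa_2\xi_1)=\Phi_\chi(\kappa_2\xi)+\langle u,\xi\rangle\,\Phi_{\chi_0}(\kappa_2[T^2])=\Phi_\chi(\kappa_2\xi)+\langle u,\xi\rangle .\qquad∎$$

**Proof of Theorem C.** Let $\xi\notin T(\pi)$. Choose $u\in H^2(\pi;\mathbb F_2)$ that vanishes on $T(\pi)$ and has $\langle u,\xi\rangle=1$. By Lemma 5.1, the corresponding central extension has an admissible function $\chi$. By Proposition 5.5, $\Phi_\chi(\kappa_2\xi)=1$. Hence $\kappa_2\xi\neq0$. ∎

## References

[BHM] M. Bökstedt, W.-C. Hsiang, I. Madsen, *The cyclotomic trace and algebraic K-theory of spaces*, Invent. Math. 111 (1993).

[CFT] T. Cochran, S. Friedl, P. Teichner, *New constructions of slice links*, arXiv:0709.2148.

[CH] T. Cochran, N. Habegger, *On the homotopy theory of simply connected four manifolds*, Topology 29 (1990).

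[Da] J. F. Davis, *The Borel/Novikov conjectures and stable diffeomorphisms of 4-manifolds*, Fields Inst. Commun. 47 (2005).

[De] C. Deninger, *p-adic entropy and a p-adic Fuglede–Kadison determinant*, arXiv:math/0608539.

[Fr] M. Freedman, *A new technique for the link slice problem*, Invent. Math. 80 (1985).

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[FT] M. Freedman, P. Teichner, *4-manifold topology II: Dwyer's filtration and surgery kernels*, Invent. Math. 122 (1995).

[HMTW] I. Hambleton, R. J. Milgram, L. Taylor, B. Williams, *Surgery with finite fundamental group*, Proc. London Math. Soc. 56 (1988).

[HR] F. Hegenbarth, D. Repovš, *Applications of controlled surgery in dimension 4: Examples*, J. Math. Soc. Japan 58 (2006).

[HU] I. Hambleton, Ö. Ünlü, *Closed manifold surgery obstructions and the Oozing Conjecture*, arXiv:2602.05003.

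[Kh] Q. Khan, *On smoothable surgery for 4-manifolds*, Algebr. Geom. Topol. 7 (2007).

[KL] V. Krushkal, R. Lee, *Surgery on closed 4-manifolds with free fundamental group*, arXiv:math/0103018.

[KNV] D. Kasprowski, J. Nicholson, S. Veselá, *Stable equivalence relations on 4-manifolds*, arXiv:2405.06637.

[KQ] V. Krushkal, F. Quinn, *Subexponential groups in 4-manifold topology*, Geom. Topol. 4 (2000).

[Kr] V. Krushkal, *4-manifold topology and collision rank of groups*, arXiv:2609.25198.

[KT] R. Kirby, L. Taylor, *A survey of 4-manifolds through the eyes of surgery*, in Ann. of Math. Stud. 149 (2001).

[OA] OpenAI, *A boundary-only obstruction to four-dimensional disk embedding*, preprint, 24 September 2026.

[Ol] R. Oliver, *Whitehead Groups of Finite Groups*, Cambridge University Press, 1988.

[Ra] A. Ranicki, *A composition formula for manifold structures*, Pure Appl. Math. Q. 5 (2009).

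[Sh] J. Shaneson, *Wall's surgery obstruction groups for $G\times\mathbb Z$*, Ann. of Math. 90 (1969).

[St] J. Stallings, *Homology and central series of groups*, J. Algebra 2 (1965).

[Wa] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., American Mathematical Society, 1999.

[Ya] M. Yamasaki, *3-manifolds and 4-dimensional surgery*, arXiv:math/0610741.
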